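\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{assu}{Assumption}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\TV}{d_{\rm TV}}

\begin{document}

\title{Total Variation Universality of Sample Covariance Spectra\\ and the Limits of Eigenvalue Tests of Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the joint law of all the eigenvalues of a large non-Gaussian sample covariance matrix, up to a vanishing error in total variation. The dimension and the sample size are comparable, the coordinates may be dependent, and the population covariance is the identity or a subcritical finite rank perturbation of it. The data either have a smooth density or carry a polynomially small amount of Gaussian noise. We show that the likelihood ratio of the spectrum with respect to the Wishart spectrum is asymptotically an explicit function of the first two spectral moments. Beyond its covariance, the population enters through a single number. In particular, if smooth i.i.d.\ entries have fourth moment three, the whole spectrum is within $o(1)$ of the Wishart spectrum in total variation. Two statistical consequences follow. No eigenvalue test that is valid under independence with unknown marginals has power above its level against the dependent but uncorrelated models considered. For a weak common factor, we obtain the exact asymptotic power envelope of all eigenvalue tests with non-Gaussian errors.
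\end{abstract}

\section{Introduction}

Panels in finance, genetics and climate science often contain about as many series as observations. Classical multivariate procedures break down for such data, and many of their replacements are built from the eigenvalues of the sample covariance matrix (see, for example, Johnstone (2001) and Bai and Silverstein (2004)). This paper asks how much information those eigenvalues contain.

Suppose that $p$ series are observed at $n$ dates, and let $x_1,\dots,x_n\in\R^p$ be the cross-sections, taken to be i.i.d. The hypotheses of interest are
\begin{equation}\label{H}
H_0:\ \text{the $p$ series are mutually independent};\qquad H_1:\ \text{they are not}.
\end{equation}
Pan, Gao, Yang and Guo (2012) test \eqref{H} by comparing the characteristic function of the empirical spectral distribution with that of the Mar\v cenko--Pastur (M-P) law. One of their aims is to detect series that are dependent but uncorrelated. They support this by simulation and leave the theory open. To learn what \emph{any} eigenvalue test can do, one needs the likelihood ratio of the whole spectrum.

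That ratio is understood for Gaussian data, where the eigenvalue density is explicit; see Onatski, Moreira and Hallin (2013). For other data, universality has been proved one class of statistics at a time. Bai and Zhou (2008) and Yaskov (2015) treat the M-P limit under dependence. Central limit theorems for linear spectral statistics are due to Bai and Silverstein (2004) and Pan and Zhou (2008) and, with dependent coordinates, to Gu\'edon et al.\ (2013) and Yin and Zhou (2026). Local statistics are treated by Tao and Vu (2012) and Pillai and Yin (2014). Under concentration of quadratic forms, Fan et al.\ (2026) and Ma and Misiakiewicz (2026) prove local laws, and Chen and Lyu (2026) prove the Tracy--Widom law. These results leave open the possibility that some other function of the eigenvalues separates a non-Gaussian or dependent sample from a Gaussian one.

We show that there is no such function, apart from what is visible in the first two spectral moments. The statement is in total variation, so it covers all measurable functions of the spectrum at once. To our knowledge it is new even for i.i.d.\ entries with four Gaussian moments.

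The proof has three parts. First, eigenvalue rigidity and a small Gaussian component bound the Fisher information of the spectrum relative to the Wishart law by a small power of $n$. Estimates of this type come from the local relaxation flow of Erd\H os, Schlein, Yau and Yin (2012). Second, we reveal noisy averages of the singular values over a growing number of blocks. The conditional Wishart law is then so strongly log-concave that this Fisher information forces the two conditional laws to agree. Gaining convexity from block averages is an idea of Bourgade, Erd\H os and Yau (2014), and conditioning on a noisy observation underlies the localization method of Eldan (2013). Third, the block averages are compared by Lindeberg replacement (Chatterjee (2006)) and Gaussian integration by parts (compare Lambert, Ledoux and Webb (2019)). For smooth densities the Gaussian component is supplied by the reverse heat flow of Erd\H os et al.\ (2010). The new point is that these ingredients together determine the entire joint law.

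Section 2 states the main theorems. Section 3 applies them to dependent but uncorrelated panels, and Section 4 to a one-factor model. Section 5 concludes. All proofs are in the Appendix.

\section{Theory and Methodology}

We begin with the assumptions. Vectors are real, and their laws may depend on $n$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

\begin{assu}\label{A1}
$c_n=p/n\to c\in(0,\infty)\setminus\{1\}$. The vectors $x_1,\dots,x_n$ are independent copies of a centred vector $x$ with covariance $\Sigma$. For constants $k$, $h_0<\sqrt c$ and $s_0>0$,
\[
\operatorname{rank}(\Sigma-I)\le k,\qquad \|\Sigma-I\|\le h_0,\qquad \Sigma\succeq s_0I .
\]
\end{assu}

\begin{assu}\label{A2}
Let $w=\Sigma^{-1/2}x$ and let $w'$ be an independent copy. For all $\varepsilon>0$, $q\ge1$ and all deterministic matrices $A$,
\begin{equation}\label{Q}
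\|w^TAw-\tr A\|_{L^q}\le C_{\varepsilon,q}\,n^\varepsilon\|A\|_F .
\end{equation}
For some $\delta\in(0,1/2]$,
\begin{equation}\label{I}
E(w^Tw')^4\le 3p^2+O(p^{2-\delta}).
\end{equation}
Finally, $\tau_n:=p^{-1}\Var(|w|^2)\to\tau\in(0,\infty)$.
\end{assu}

\begin{assu}\label{A3}
$x=y+\sqrt t\,g$, where $g\sim N(0,I_p)$ is independent of $y$ and $t\ge n^{-\delta_0}$. Here $\delta_0>0$ is the constant in Theorem \ref{T1}.
\end{assu}

The case $\Sigma=I$ is that of uncorrelated series. Assumption \ref{A2} requires no independence between coordinates. For i.i.d.\ coordinates $\tau=Ew_1^4-1$, and for Gaussian data $\tau=2$.

Put $X=(x_1,\dots,x_n)$, $S=XX^T/n$ and $N=\min(p,n)$. Let $\nu_n$ be the joint law of the eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ of $S$. Let $S^G$ be the sample covariance matrix of a $N(0,\Sigma)$ sample, and let $\mu_{n,\Sigma}$ be the law of its eigenvalues. With $P(\lambda)=\lambda^2-2(1+c_n)\lambda$, define $V=(V_1,V_2)$ by
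\begin{equation}\label{V}
V_1=\frac{\tr S-\tr\Sigma}{\sqrt{2c_n}},\qquad V_2=\frac{\tr P(S)-E\tr P(S^G)}{2c_n}.
\end{equation}
Let $Q_\tau=N(0,\tau/2)\otimes N(\tau/2-1,1)$. Its density with respect to the standard normal law $Q_2$ is
\[
L_\tau(v)=\sqrt{\frac2\tau}\,\exp\Big\{\Big(\frac12-\frac1\tau\Big)v_1^2+\frac{\tau-2}{2}\,v_2-\frac{(\tau-2)^2}{8}\Big\}.
\]
We write $\TV(\nu,\nu')=\sup_A|\nu(A)-\nu'(A)|$.

\begin{thm}\label{T1}
There is $\delta_0>0$, depending only on $\delta$, such that the following holds under Assumptions \ref{A1}--\ref{A3}.

1) The laws $\nu_n$ and $\mu_{n,\Sigma}$ are mutually contiguous, $V$ converges in distribution to $Q_\tau$ under $\nu_n$, and
\begin{equation}\label{main}
\frac{d\nu_n}{d\mu_{n,\Sigma}}(\lambda_1,\dots,\lambda_N)-L_\tau(V)\longrightarrow0
\end{equation}
in probability under either law.

2) If two models have the same $\Sigma$ and the same $\tau$, their eigenvalue laws satisfy $\TV(\nu_n,\nu_n')\to0$. In particular $\TV(\nu_n,\mu_{n,\Sigma})\to0$ if and only if $\tau=2$.
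\end{thm}

For smooth densities no noise is needed.

\begin{thm}\label{T2}
Let Assumption \ref{A1} hold. Suppose that $w=\Sigma^{-1/2}x$ consists of independent blocks of a fixed dimension $b\ge1$, each distributed as a fixed centred isotropic vector $u\in\R^b$. Suppose that $u$ has a smooth positive density $f$ and that
\begin{equation}\label{smooth}
\int\big(|v|+|\partial^jf(v)|/f(v)\big)^qf(v)\,dv<\infty
\end{equation}
for every $q\ge1$ and every multi-index $j$. Then part 1) of Theorem \ref{T1} holds with $\tau=\Var(|u|^2)/b$. Part 2) holds for any two models covered by either theorem.
\end{thm}

\begin{rmk}
The case $b=1$ is the classical model with i.i.d.\ entries, for instance with a logistic density or a density proportional to $e^{-av^4}$. Some smoothness is necessary: for $\pm1$ entries $\nu_n$ is discrete, and its distance from the Wishart law equals one.
\end{rmk}

\begin{rmk}
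By contiguity, every property that the Wishart spectrum has with probability tending to one also holds under $\nu_n$. If $\tau=2$, every distributional limit theorem for the Wishart spectrum transfers unchanged. This includes extreme gaps, linear statistics with rough test functions, and joint laws across different scales. For general $\tau$, a limit theorem transfers unchanged whenever the statistic is asymptotically independent of $V$ under the Wishart law.
\end{rmk}

An \emph{eigenvalue test} is any measurable, possibly randomized, test based on $(\lambda_1,\dots,\lambda_N)$. The test of Pan et al.\ (2012) is an example.

\begin{cor}\label{C1}
Consider any alternative with $\Sigma=I$ covered by Theorem \ref{T1} or \ref{T2}, with parameter $\tau_1$. Let $0<\alpha<1$.

1) If an eigenvalue test has asymptotic level $\alpha$ under every i.i.d.\ null satisfying \eqref{smooth}, its asymptotic power is at most $\alpha$.

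2) Against one specified such null, with parameter $\tau_0$, the largest asymptotic power of a level $\alpha$ eigenvalue test is the Neyman--Pearson power for $Q_{\tau_0}$ against $Q_{\tau_1}$. This power is less than one, and it is attained by a test based on $\tr S$ and $\tr S^2$.
\end{cor}

\section{Applications in nonlinear MA, stochastic volatility and pairwise independent structures}

In this section $\Sigma=I$ and the series are $m$-dependent in the cross-sectional index. Lemma \ref{Lm} shows that \eqref{Q} and \eqref{I} then follow from bounded moments. For a stationary sequence, $\tau=\sum_l\operatorname{Cov}(w_0^2,w_l^2)$.

\medskip\noindent{\bf Example 3.1.} Pan et al.\ (2012) simulate the nonlinear moving average
\[
R_i=Z_{i-1}Z_{i-2}(Z_{i-2}+Z_i+1).
\]
With i.i.d.\ standard normal $Z_i$, it is $2$-dependent, uncorrelated and has variance $5$. Let $w_i=\sqrt{(1-t)/5}\,R_i+\sqrt t\,g_i$, where the noise level $t\in(0,1)$ is fixed but arbitrarily small. Theorem \ref{T1} applies, so no eigenvalue test is consistent against this standardized model. A test can reject the unstandardized series merely because its variance is not one.

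\medskip\noindent{\bf Example 3.2.} Let $w_i=v_ig_i$, where the volatility $(v_i)$ is stationary, $m$-dependent and independent of the i.i.d.\ standard normal sequence $(g_i)$. Suppose that $v_i$ is bounded below by a positive constant, has all moments, and satisfies $Ev_i^2=1$. Assumption \ref{A3} holds with no added noise. The spectrum sees the whole volatility process only through
\[
\tau=3Ev_0^4-1+2\sum_{l\ge1}\operatorname{Cov}(v_0^2,v_l^2).
\]
It cannot distinguish volatility clustering from independent series with a different kurtosis.

\medskip\noindent{\bf Example 3.3.} Let $w$ consist of independent triples $\sqrt{1-t}\,(\epsilon_1,\epsilon_2,\epsilon_1\epsilon_2)+\sqrt t\,g$, with independent random signs $\epsilon_1,\epsilon_2$ and fixed $t\in(0,1)$. The coordinates are pairwise independent, so $\tau$ is the same as for independent series with the same marginals. The two spectra merge in total variation. Here even complete knowledge of the marginals gives an eigenvalue test no power.

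\section{A one-factor panel data model}

We now allow linear dependence through one common factor:
\begin{equation}\label{fac}
x=(I+hvv^T)^{1/2}w,\qquad |v|=1 .
\end{equation}
For $h>\sqrt c$ the largest eigenvalue detects the factor (Baik, Ben Arous and P\'ech\'e (2005)). For $h<\sqrt c$ and Gaussian $w$, Onatski et al.\ (2013) found the power envelope of eigenvalue tests. For non-Gaussian errors, Jung, Chung and Lee (2021) optimized over linear spectral statistics. Perry et al.\ (2018) showed in the related Wigner model that transforming the entries can beat the threshold. The next theorem shows that the eigenvalues alone cannot beat it, and gives their exact power.

\begin{thm}\label{T3}
Let $w$ be an isotropic model covered by Theorem \ref{T1} or \ref{T2}, and fix $0<h<\sqrt c$. For any sequence of unit vectors $v$, the eigenvalue laws of $w$ and of \eqref{fac} are mutually contiguous. The largest asymptotic power of a level $\alpha$ eigenvalue test between them is $\Phi(d-\Phi^{-1}(1-\alpha))$, where $\Phi$ is the standard normal distribution function and
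\[
d^2=-\frac12\log\Big(1-\frac{h^2}{c}\Big)+\Big(\frac1\tau-\frac12\Big)\frac{h^2}{c}.
\]
\end{thm}

\section{Conclusions}

For the models studied here, the spectrum is asymptotically a Wishart spectrum reweighted by a function of two traces. The eigenvalues therefore retain the information about the covariance and one further number. Nonlinear dependence affects only that number, where it is confounded with kurtosis. To detect it, one must use more than the spectrum of the raw data, as Pan et al.\ (2012) do when they square an ARCH series. We have not treated the case $c=1$, population covariances far from the identity, or rough densities without added noise. The exponent $\delta_0$ has not been optimized.

\section{Appendix}

Throughout the Appendix we write $c$ for $c_n$, and put $\kappa=\tau_n-2$. For deterministic $B>0$, the notation $A\prec B$, or $A=O_\prec(B)$, means that $\|A\|_{L^q}\le C_{\varepsilon,q}n^\varepsilon B$ for all $\varepsilon>0$ and $q\ge1$. An event has \emph{high probability} if it fails with probability $O(n^{-D})$ for every $D$.

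Let $F_c$ be the M-P law, with edges $\lambda_\pm=(1\pm\sqrt c)^2$ and Stieltjes transform $m(z)$, so that $1/m=(1+cm)^{-1}-z$. The measure $d\varrho=\lambda\,dF_c$ is the semicircle law with mean $1+c$ and variance $c$. The function $\omega=cm/(1+cm)=c(1+zm)$ solves $\omega^2=(1+c-z)\omega-c$, and
\begin{equation}\label{om}
\omega(z)=c\int\frac{d\varrho(\lambda)}{\lambda-z},\qquad
\omega(z)^2=-c\int\frac{\lambda-1-c}{\lambda-z}\,d\varrho(\lambda),\qquad |\omega|\le\sqrt c .
\end{equation}
We work with the singular values $\sigma=(\sigma_i)_{i\le N}$, $\sigma_i=\sqrt{n\lambda_i}$, and keep the names $\nu_n$, $\mu_{n,\Sigma}$ for their laws. Their classical locations $\gamma_i>0$ are given by $F_c([\gamma_i^2/n,\infty))=(i-\frac12)/p$.

Call $\Sigma^{1/2}W$ \emph{admissible} if $\Sigma$ is as in Assumption \ref{A1} and the $p\times n$ matrix $W$ has independent, centred, isotropic columns satisfying \eqref{Q} with common constants. The columns need not have the same law.

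\medskip\noindent{\bf A.1 \ Some useful lemmas}

\begin{lem}[Pillai and Yin (2014); Fan et al.\ (2026); Ma and Misiakiewicz (2026)]\label{Lloc}
Let $W$ be as above, $S_0=WW^T/n$ and $\varepsilon>0$. With high probability,
\[
|\lambda_i(S_0)-\gamma_i^2/n|\le n^{-2/3+\varepsilon}\min(i,N+1-i)^{-1/3},\qquad i\le N .
\]
For deterministic unit vectors $u,v$, with high probability,
\[
|u^T(S_0-z)^{-1}v-m(z)u^Tv|\le n^{-1/5+\varepsilon}
\]
uniformly over $\operatorname{Im}z=n^{-3/5}$ and $\operatorname{Re}z$ in a fixed compact subset of $(0,\infty)$.
\end{lem}

These are eigenvalue rigidity and the isotropic local law. The second is used only when $\Sigma\ne I$. For independent entries, see also Bloemendal et al.\ (2014).

For $\nu=f\mu$, write $D(\nu|\mu)=\int\log f\,d\nu$ and $J(\nu|\mu)=\int|\nabla\log f|^2d\nu$.

\begin{lem}[Bakry--\'Emery criterion; see Bobkov and Ledoux (2000)]\label{Llsi}
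If $\mu\propto e^{-\mathcal H}$ on an open convex set and $\nabla^2\mathcal H\succeq\rho I$, then $D(\nu|\mu)\le J(\nu|\mu)/(2\rho)$.
\end{lem}

\begin{lem}\label{Lou}
Let $G$ have the standard Gaussian law $\Gamma$ on a Euclidean space and be independent of $Y$. For $0<t<1$, the law $\nu$ of $\sqrt{1-t}\,Y+\sqrt t\,G$ satisfies $J(\nu|\Gamma)\le4t^{-2}W_2^2(Y,G)$, where $W_2$ is the quadratic Wasserstein distance between the laws.
\end{lem}

\begin{proof}
This is a standard regularization estimate. Let $D_s$ and $J_s$ be the entropy and Fisher information along the Ornstein--Uhlenbeck flow started from $Y$. The law $\nu$ is reached at time $T=-\frac12\log(1-t)\ge t/2$. Joint convexity of relative entropy gives $D_{T/2}\le W_2^2/(2(e^T-1))\le W_2^2/(2T)$. Also $D_s'=-J_s$, and $J_s$ is nonincreasing (Bakry, Gentil and Ledoux (2014), Chapter 5). Hence $J_T\le2D_{T/2}/T\le W_2^2/T^2$.
\end{proof}

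\begin{lem}[Helffer--Sj\"ostrand formula]\label{Lhs}
Let $\varphi$ be smooth and supported in a fixed compact interval. There is a complex measure $\pi_\varphi$ on a fixed bounded subset of $\mathbb C\setminus\R$ such that
\[
\varphi'(\lambda)=\int\frac{d\pi_\varphi(z)}{\lambda-z}\quad(\lambda\in\R),\qquad \int|\operatorname{Im}z|^{-20}\,d|\pi_\varphi|\le C\|\varphi\|_{C^{22}} .
\]
\end{lem}

Here $\pi_\varphi$ has density $\pi^{-1}\bar\partial\psi$, where $\psi$ is the almost analytic extension of $\varphi'$ of order $20$.

\begin{lem}\label{Lm}
Let $w$ be centred, isotropic and $m$-dependent for a fixed $m$, with $\sup_{n,i}E|w_i|^q<\infty$ for every $q$. Then \eqref{Q} holds, and \eqref{I} holds with $\delta=1/2$.
\end{lem}

\begin{proof}
Joint cumulants of a fixed order are bounded, and vanish unless all the indices lie within a bounded distance of one another. For even $q$, expand $E(w^TAw-\tr A)^q$ over partitions of the $2q$ index positions. Because of the centring, only partitions in which every block meets at least two of the $q$ factors contribute. Fix the offsets between the indices inside each block, which can be done in boundedly many ways. What remains is a sum of products of $q$ entries of $A$, in which each summation index occurs in at least two factors. The generalized H\"older inequality (Finner (1992)) bounds this sum by $\|A\|_F^q$. This proves \eqref{Q}. Next, $E(w^Tw')^4=\sum_{i,j,k,l}(Ew_iw_jw_kw_l)^2$. The fourth cumulant tensor has $O(p)$ nonzero entries, so this sum is $3p^2+O(p)$.
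\end{proof}

\medskip\noindent{\bf A.2 \ Proofs of main theorems}

\medskip
We take $\delta_0\le1/100$ and put $r=n^{\delta_0}$. The value of $\delta_0$ is fixed in the proof of Theorem \ref{T1}.

\begin{lem}\label{Lrig}
Let $X$ be admissible. With high probability, $\lambda_1,\dots,\lambda_N$ lie within $n^{-1/2}$ of $[\lambda_-,\lambda_+]$. Moreover
\begin{equation}\label{rig}
|\sigma-\gamma|\prec1,\qquad \tr\varphi(S)-p\int\varphi\,dF_c\prec\|\varphi'\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
Put $\Delta=\Sigma-I$ and $R(z)=(S_0-z)^{-1}$. The ratios $\sigma_i(X)/\sigma_i(W)$ are bounded above and below. So with high probability $\lambda_1,\dots,\lambda_N$ lie in a fixed compact subset of $(0,\infty)$. Let $\lambda$ be a point of this set at distance more than $n^{-1/2}$ from $[\lambda_-,\lambda_+]$, and let $z=\lambda+in^{-3/5}$.

By Lemma \ref{Lloc}, every eigenvalue of $S_0$ is at distance at least $\operatorname{Im}z$ from $\lambda$. The spectral decomposition then gives
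\[
|u^T(R(\lambda)-R(z))v|^2\le2\operatorname{Im}(u^TR(z)u)\operatorname{Im}(v^TR(z)v).
\]
Since $\operatorname{Im}m(z)=o(1)$, the compression of $R(\lambda)$ to the range of $\Delta$ is $m(\lambda)I+o(1)$, uniformly in $\lambda$. Now
\[
\det(S-\lambda)=\det(S_0-\lambda)\det\big(I+\Delta(I+\lambda R(\lambda))\big).
\]
By \eqref{om}, $\|\Delta\|\,|1+\lambda m(\lambda)|\le h_0/\sqrt c$, which is bounded away from one. So the determinant is nonzero. This proves the first claim.

As $X-W$ has rank at most $k$, we have $\sigma_{i+k}(W)\le\sigma_i(X)\le\sigma_{i-k}(W)$ whenever the indices are in range. Together with Lemma \ref{Lloc} and the first claim, this gives, with high probability,
\[
|\sigma-\gamma|^2\le C+Cn^{-1/3+2\varepsilon}\sum_{i\le N}i^{-2/3}\le Cn^{2\varepsilon}.
\]
The exceptional event is negligible because $\|X\|_F\prec n$. Finally $\sum_i|\lambda_i-\gamma_i^2/n|\le|\sigma-\gamma||\sigma+\gamma|/n\prec1$, which gives the second bound in \eqref{rig}.
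\end{proof}

\begin{lem}\label{Lfi}
Under Assumptions \ref{A1}--\ref{A3}, the density $d\nu_n/d\mu_{n,I}$ is smooth and positive, and $J(\nu_n|\mu_{n,I})\le r^3$ for large $n$. The same holds for $\mu_{n,\Sigma}$ in place of $\nu_n$.
\end{lem}

\begin{proof}
Moving part of the noise into $y$, we may take $t=1/r$. Then $X=\sqrt{1-t}\,Y+\sqrt t\,G$, where the columns of $Y$ have covariance $I+\Delta/(1-t)$. Since
\[
y^TAy-E(y^TAy)=E(x^TAx-\tr\Sigma A\mid y),
\]
Jensen's inequality shows that $Y$ is admissible, with slightly changed constants.

Let $O_1,O_2$ be independent Haar orthogonal matrices. We can couple $O_1YO_2$ with a standard Gaussian matrix so that they have the same singular vectors. Hence
\[
W_2^2(O_1YO_2,G)\le E|\sigma(Y)-\sigma(G)|^2\prec1
\]
by Lemma \ref{Lrig}. By Lemma \ref{Lou}, the law of $O_1XO_2$ has Fisher information $O_\prec(r^2)$ relative to the Gaussian law.

The density of $O_1XO_2$ relative to the Gaussian law is smooth, positive and invariant under left and right rotations.  It therefore equals $f(\sigma(\cdot))$ with $f=d\nu_n/d\mu_{n,I}$. The matrix gradients $\nabla\sigma_i=u_iv_i^T$, formed from the singular vectors, are orthonormal. So the Fisher information of the matrix equals $J(\nu_n|\mu_{n,I})$. The last assertion follows because $N(0,\Sigma)$ satisfies Assumptions \ref{A1}--\ref{A3}.
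\end{proof}

We next reduce total variation to a comparison of block averages. Set $K=\lceil r^{12}\rceil$ and $\vartheta=r^{-2}$. Split $\{1,\dots,N\}$ into consecutive blocks $B_1,\dots,B_K$ of sizes between $N/(2K)$ and $2N/K$. Define $M=(M_1,\dots,M_K)$ and the convex set $\C$ by
\[
M_a(\sigma)=|B_a|^{-1/2}\sum_{i\in B_a}(\sigma_i-\gamma_i),\qquad
\C=\{\sigma_1>\dots>\sigma_N>0,\ |\sigma-\gamma|<r\}.
\]
Let $\mu_\C$ be $\mu_{n,I}$ conditioned on $\C$. For measurable $h:\R^K\to[0,1]$, let $h_\vartheta$ be the convolution of $h$ with $N(0,\vartheta^2I_K)$.

\begin{lem}\label{Ltv}
For probability measures $\nu^1,\nu^2$ on $\C$,
\[
\TV(\nu^1,\nu^2)\le\sup_h\Big|\int h_\vartheta(M)\,d(\nu^1-\nu^2)\Big|+\frac C{r^2}\sum_{j=1}^2J(\nu^j|\mu_\C)^{1/2}.
\]
\end{lem}

\begin{proof}
The Wishart density gives $\mu_\C\propto e^{-\mathcal H}$, where
\[
\mathcal H=\frac{|\sigma|^2}2-|n-p|\sum_i\log\sigma_i-\sum_{i<j}\big\{\log(\sigma_i-\sigma_j)+\log(\sigma_i+\sigma_j)\big\}.
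\]
Every term is convex. The M-P density vanishes like a square root at its edges. Hence, on $\C$, two indices in the same block satisfy
\[
|\sigma_i-\sigma_j|\le C\sqrt n\,K^{-2/3}+2r\le C'\sqrt n\,K^{-2/3}.
\]
Let $\Pi$ be the orthogonal projection of $\R^N$ onto the vectors that are constant on blocks. Keeping only pairs in the same block, we get
\[
v^T\nabla^2\mathcal H\,v\ \ge\ \frac{K^{4/3}}{Cn}\sum_a\sum_{i<j\in B_a}(v_i-v_j)^2\ \ge\ \frac{K^{1/3}}{C'}\,|v-\Pi v|^2 .
\]

Now observe $U=M(\sigma)+\vartheta g$, with an independent $g\sim N(0,I_K)$. Conditioning on $U$ adds $|M(\sigma)-U|^2/(2\vartheta^2)$ to $\mathcal H$, and so adds $\vartheta^{-2}\Pi$ to its Hessian. The potential of $\mu_\C(\cdot|U)$ therefore has Hessian at least $C^{-1}r^4I$.

The density of $\nu^j(\cdot|U)$ relative to $\mu_\C(\cdot|U)$ is a constant multiple of $d\nu^j/d\mu_\C$. Apply Lemma \ref{Llsi} for each value of $U$, and average over the law of $U$ under $\nu^j$. This gives
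\[
E\,D\big(\nu^j(\cdot|U)\,\big|\,\mu_\C(\cdot|U)\big)\le Cr^{-4}J(\nu^j|\mu_\C).
\]
By Pinsker's inequality, $\nu^j$ is within $Cr^{-2}J(\nu^j|\mu_\C)^{1/2}$ of the law obtained by drawing $U$ under $\nu^j$ and then drawing $\sigma$ from $\mu_\C(\cdot|U)$. The second draw is the same for $j=1,2$. So the two resulting laws are no farther apart than the two laws of $U$, and that distance is the supremum in the statement.
\end{proof}

The next two lemmas compare smooth linear statistics, with an error that is polynomial in their number and in their derivatives. Define a bilinear form on symmetric matrices by
\[
\K(A,B)=E(w^TAw-\tr A)(w^TBw-\tr B)-2\tr AB .
\]
Thus $\K(I,I)=\kappa p$. Regard $\K$ as a self-adjoint operator for the Frobenius inner product, and put $\|A\|_\K^2=\tr(\bar A\,|\K|(A))$. Then $|\K(A,B)|\le\|A\|_\K\|B\|_\K$, and \eqref{Q} gives $\|\K\|\prec1$.

Below, $z$ ranges over a bounded subset of $\mathbb C\setminus\R$ and $\eta=|\operatorname{Im}z|$. If $\xi$ is the Stieltjes transform at $z$ of a finite positive measure on $[0,\infty)$, then $\operatorname{Im}(z\xi)/\operatorname{Im}z\ge0$. Consequently
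\begin{equation}\label{den}
|1+\xi|^{-1}\le|z|/\eta .
\end{equation}

\begin{lem}\label{LK}
Let Assumptions \ref{A1} and \ref{A2} hold. Delete one column from an admissible matrix, and let $S'$ be the resulting sample covariance matrix, still normalized by $n$. Put $A(z)=\Sigma^{1/2}(S'-z)^{-1}\Sigma^{1/2}$. Then
\[
E\|A(z)-m(z)I\|_\K^2\prec n^{1-\delta/2}\eta^{-12}.
\]
\end{lem}

\begin{proof}
We first bound the trace norm of $\K$. The operator $\K+2$ is the covariance operator of $ww^T$. By \eqref{Q},
\begin{align*}
\tr(\K+2)&=E|w|^4-p=p^2+O_\prec(p),\\
\tr(\K+2)^2&=E\big\{(w^Tw')^2-|w|^2-|w'|^2+p\big\}^2=E(w^Tw')^4-p^2+O_\prec(p^{3/2}).
\end{align*}
The space of symmetric matrices has dimension $p(p+1)/2$. Hence
\[
\tr\K^2=E(w^Tw')^4-3p^2+O_\prec(p^{3/2})\prec n^{2-\delta},\qquad \tr|\K|\prec n^{2-\delta/2}.
\]

Let $R$ be the resolvent of $\Sigma^{-1/2}S'\Sigma^{-1/2}=n^{-1}\sum_iw_iw_i^T$. The matrix $A(z)-R$ has bounded rank and norm $O(\eta^{-1})$, so it suffices to treat $R$. Let $R_i$ be the resolvent with column $i$ also deleted, and let $\xi_i=w_i^TR_iw_i/n$. Fix a real symmetric $B$ with $\|B\|_F=1$. Then
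\[
\tr B(R_i-R)=\frac{w_i^TR_iBR_iw_i/n}{1+\xi_i}.
\]
Replace both quadratic forms by their means over $w_i$. The numerator has mean $O(n^{-1/2}\eta^{-2})$ and fluctuation $O_\prec(n^{-1}\eta^{-2})$, while $\xi_i$ has fluctuation $O_\prec(n^{-1/2}\eta^{-1})$. By \eqref{den}, the replacement costs $O_\prec(n^{-1}\eta^{-5})$. The Efron--Stein inequality gives
\begin{equation}\label{var}
\Var(\tr BR)\prec n^{-1}\eta^{-10}.
\end{equation}

For the mean, use the identity
\[
\tr B+z\tr BR=\frac1n\sum_i\frac{w_i^TBR_iw_i}{1+\xi_i}.
\]
By \eqref{Q} and \eqref{rig}, we have $w_i^TBR_iw_i\prec n^{1/2}\eta^{-1}$ and $\xi_i-cm\prec n^{-1/2}\eta^{-2}$. Also $\tr B(R_i-R)\prec n^{-1/2}\eta^{-3}$. Taking expectations,
\[
\tr B=\big\{(1+cm)^{-1}-z\big\}E\tr BR+O_\prec(\eta^{-5})=m^{-1}E\tr BR+O_\prec(\eta^{-5}).
\]
Since $B$ is arbitrary, $\|ER-mI\|_F\prec\eta^{-6}$. Finally, apply \eqref{var} to an orthonormal eigenbasis of $\K$:
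\[
E\|R-mI\|_\K^2\prec\eta^{-12}+n^{-1}\eta^{-10}\tr|\K|\prec n^{1-\delta/2}\eta^{-12}.\qedhere
\]
\end{proof}

Define two linear functionals
\[
\ell_1(\varphi)=\int\varphi'\,d\varrho,\qquad \ell_2(\varphi)=\frac1{2c}\int(\lambda-1-c)\varphi'(\lambda)\,d\varrho(\lambda).
\]
Fix a smooth cutoff, supported in a compact interval $\mathcal J$ and equal to one on $[0,\lambda_++1]$ for all large $n$. Let $P_1$ and $P_2$ be its products with $\lambda$ and $P(\lambda)$. Then $\ell_i(P_j)=1$ if $i=j$, and $\ell_i(P_j)=0$ otherwise.

\begin{lem}\label{Llow}
Let Assumptions \ref{A1} and \ref{A2} hold, and let $1\le K\le\Lambda$. Let $\varphi_1,\dots,\varphi_K$ be smooth and supported in $\mathcal J$, with $\|\varphi_a\|_{C^{22}}\le\Lambda$ and $\ell_1(\varphi_a)=\ell_2(\varphi_a)=0$. Let $H:\R^{2+K}\to\R$ and its partial derivatives up to order three be bounded by $\Lambda$. Put $Z=(\tr\varphi_a(S))_a$ and $Z^G=(\tr\varphi_a(S^G))_a$, and let $V^*\sim Q_{\tau_n}$ be independent of $Z^G$. Then, for an absolute constant $C_0$,
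\[
|EH(V,Z)-EH(V^*,Z^G)|\prec\Lambda^{C_0}n^{-\delta/4}.
\]
\end{lem}

\begin{proof}
Each estimate below holds up to a fixed power of $\Lambda$, which we omit.

\emph{Step 1: replacing the columns.} Write $x_j=\Sigma^{1/2}w_j$, and let $g_1,\dots,g_n$ be independent standard Gaussian vectors, independent of $X$. The $j$th hybrid matrix is $\Sigma^{1/2}(w_1,\dots,w_j,g_{j+1},\dots,g_n)$. For each hybrid we evaluate $H$ at the following point. The first coordinate is always $V_1$ of the \emph{original} matrix $X$. The second is $V_2$ of the hybrid, plus $(n-j)\kappa/(2n)$. The remaining coordinates are $Z$ of the hybrid. By Lemma \ref{Lrig} we may compute $V_2$ with $P_2$ in place of $P$. All the functions $\varphi\in\{P_2/(2c),\varphi_1,\dots,\varphi_K\}$ satisfy $\ell_1(\varphi)=0$.

To compare hybrids $j$ and $j-1$, condition on all $w_i,g_i$ with $i\ne j$. Let $S'$ and $A(z)$ be as in Lemma \ref{LK}, with column $j$ deleted. For $u\in\{w_j,g_j\}$ put
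\[
\bar\xi(z)=\tr A(z)/n,\qquad \zeta(z)=u^TA(z)u/n-\bar\xi(z).
\]
Then $\zeta\prec n^{-1/2}\eta^{-1}$ and $\bar\xi-cm\prec n^{-1}\eta^{-2}$.

Differentiate $\tr\varphi(S'+s\Sigma^{1/2}uu^T\Sigma^{1/2}/n)$ in $s$, apply Lemma \ref{Lhs} and the Sherman--Morrison formula, and integrate over $0\le s\le1$. This shows that inserting the column increases $\tr\varphi$ by $\int\log(1+\bar\xi+\zeta)\,d\pi_\varphi$. The bound \eqref{den} holds along the segment from $\bar\xi$ to $\bar\xi+\zeta$. So, apart from a term that does not depend on $u$, the increase is
\begin{equation}\label{inc}
D_\varphi(u)=\int\Big\{\frac{\zeta}{1+\bar\xi}-\frac{\zeta^2}{2(1+\bar\xi)^2}\Big\}d\pi_\varphi+O_\prec(n^{-3/2}).
\end{equation}

For both choices of $u$, the variable $\zeta$ has conditional mean zero. The conditional means of $\zeta(z)\zeta(z')$ differ by $n^{-2}\K(A(z),A(z'))$. Lemma \ref{LK} and the Cauchy--Schwarz inequality give
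\[
E\big|\K(A(z),A(z'))-\kappa p\,m(z)m(z')\big|\prec n^{1-\delta/4}(\eta\eta')^{-6}.
\]
By \eqref{om},
\[
\int\omega\,d\pi_\varphi=c\,\ell_1(\varphi),\qquad \int\omega^2d\pi_\varphi=-2c^2\ell_2(\varphi).
\]
Let $E_j$ be the conditional expectation, and let $\approx$ denote equality up to an error whose $L^1$ norm is $O_\prec(n^{-1-\delta/4})$. We obtain
\begin{align*}
E_jD_\varphi(w_j)-E_jD_\varphi(g_j)&\approx-\frac\kappa{2p}\int\omega^2d\pi_\varphi=\frac{\kappa c}n\,\ell_2(\varphi),\\
E_j(D_\varphi D_\psi)(w_j)-E_j(D_\varphi D_\psi)(g_j)&\approx\frac{\kappa c}n\,\ell_1(\varphi)\ell_1(\psi)=0 .
\end{align*}
The first difference is zero for each $\varphi_a$. For $P_2/(2c)$ it is $\kappa/(2n)$, which is cancelled by the deterministic shift in the second coordinate.

In both hybrids, column $j$ contributes $e=(w_j^T\Sigma w_j-\tr\Sigma)/(n\sqrt{2c})$ to the first coordinate. Independence gives $E_j[eD_\varphi(g_j)]=0$. Since $\|\Sigma-I\|_F=O(1)$, the estimates above also give
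\[
E_j[eD_\varphi(w_j)]\approx\int\frac{2\tr\Sigma A+\K(\Sigma,A)}{n^2\sqrt{2c}\,(1+\bar\xi)}\,d\pi_\varphi\approx\frac{\tau_nc\,\ell_1(\varphi)}{n\sqrt{2c}}=0 .
\]
Thus the two increment vectors have the same first and second conditional moments in the sense of $\approx$, and both are $O_\prec(n^{-1/2})$. Expand $H$ to second order at their common base point and sum over $j$. With $V_2^G$ the statistic $V_2$ of the Gaussian sample,
\[
EH(V_1,V_2,Z)=EH(V_1,V_2^G+\kappa/2,Z^G)+O_\prec(n^{-\delta/4}).
\]
On the right, $V_1$ is independent of the Gaussian sample. It is a sum of $n$ i.i.d.\ centred terms of size $O_\prec(n^{-1/2})$, with total variance $\tau_n/2+O_\prec(n^{-1/2})$. The scalar Lindeberg argument replaces it by $V_1^*$ at a cost $O_\prec(n^{-1/2})$.

\emph{Step 2: separating $V_2^G$ from $Z^G$.} Let $G=(g_1,\dots,g_n)$, $S_0=GG^T/n$ and $\theta=1+c+1/n$. Put
\[
T=(\tr S_0^2-2\theta\tr S_0+\theta p)/(2c).
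\]
The Ornstein--Uhlenbeck generator $\mathcal L$ in the entries of $G$ satisfies
\[
\mathcal L\tr S_0=2p-2\tr S_0,\qquad \mathcal L\tr S_0^2=4\theta\tr S_0-4\tr S_0^2 .
\]
So $\mathcal LT=-4T$, and $E[TF]=\frac14E\langle\nabla T,\nabla F\rangle$ for smooth $F$ of polynomial growth.

We have $\nabla\tr\varphi(S^G)=(2/n)\Sigma^{1/2}\varphi'(S^G)\Sigma^{1/2}G$. As $\Sigma-I$ has bounded rank, $\|\nabla(T-V_2^G)\|_F\prec n^{-1/2}$. Both variables are centred, so the Gaussian Poincar\'e inequality gives $E|T-V_2^G|\prec n^{-1/2}$. For $\varphi,\psi\in\{P,\varphi_1,\dots,\varphi_K\}$, Lemma \ref{Lrig} gives
\begin{align*}
\langle\nabla\tr\varphi(S^G),\nabla\tr\psi(S^G)\rangle&=\frac4n\tr\big[\Sigma\varphi'(S^G)S^G\psi'(S^G)\big]\\
&=4c\int\varphi'\psi'\,d\varrho+O_\prec(n^{-1}).
\end{align*}
Hence $\|\nabla T\|_F^2=4+O_\prec(n^{-1/2})$. Since $\ell_2(\varphi_a)=0$, also $\langle\nabla T,\nabla Z_a^G\rangle\prec n^{-1/2}$.

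Let $g$ be an independent standard normal variable. For $0\le s\le\pi/2$, evaluate $H$ at $(V_1^*,\,T\cos s+g\sin s+\kappa/2,\,Z^G)$. Integration by parts in $G$ and in $g$ gives
\[
\frac d{ds}EH=\sin s\cos s\,E\Big[\partial_2^2H\Big(1-\frac{\|\nabla T\|_F^2}4\Big)\Big]-\frac{\sin s}4\sum_aE\big[\partial_2\partial_{2+a}H\,\langle\nabla T,\nabla Z_a^G\rangle\big].
\]
This is $O_\prec(n^{-1/2})$. Integrating over $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemma \ref{Llow}, with a fixed $H$, shows that $V$ converges in distribution to $Q_\tau$ under $\nu_n$ and to $Q_2$ under $\mu_{n,\Sigma}$.

\emph{Step 1: localization.} Fix $\chi=\chi_0^2$, where $\chi_0:\R^2\to[0,1]$ is smooth, compactly supported and not identically zero. Define
\[
\nu^1=\chi(V)1_\C\,\nu_n,\qquad \nu^2=\chi(V)L_{\tau_n}(V)1_\C\,\mu_{n,\Sigma}.
\]
By Lemma \ref{Lrig}, $\C$ has high probability under both $\nu_n$ and $\mu_{n,\Sigma}$. So both total masses tend to $\int\chi\,dQ_\tau>0$. On $\C$, the gradients of $V_1$ and $V_2$ with respect to $\sigma$ are bounded. Lemma \ref{Lfi} therefore shows that the normalized versions of $\nu^1$ and $\nu^2$ have Fisher information $O(r^3)$ relative to $\mu_\C$. By Lemma \ref{Ltv}, $\nu^1-\nu^2$ tends to zero in total variation once we show that
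\begin{equation}\label{goal}
\sup_h\Big|\int h_\vartheta(M)\,d(\nu^1-\nu^2)\Big|\to0 .
\end{equation}

\emph{Step 2: block averages are nearly linear spectral statistics.} Put $\epsilon=r^{-32}$. Choose a smooth $\psi_a:\R\to[0,1]$ that equals one on the interval spanned by $\{\gamma_i/\sqrt n:i\in B_a\}$, vanishes at distance more than $\epsilon$ from it, and has $\|\psi_a^{(j)}\|_\infty\le C_j\epsilon^{-j}$. The M-P density is bounded, so $\psi_a(\gamma_i/\sqrt n)=1_{B_a}(i)$ for all but $Cn\epsilon$ indices $i$. Let $\Psi_a(s)=\int_0^s\psi_a$ and
\[
\hat M_a=\sqrt{n/|B_a|}\,\sum_i\big\{\Psi_a(\sigma_i/\sqrt n)-\Psi_a(\gamma_i/\sqrt n)\big\}.
\]
On $\C$, Taylor's formula and the Cauchy--Schwarz inequality give
\[
|\hat M_a-M_a|\le C\sqrt{K\epsilon}\,r+C\sqrt K\,r^2/(n\epsilon).
\]
Hence $|\hat M-M|\le Cr^{-3}$. The function $h_\vartheta$ is $\vartheta^{-1}$-Lipschitz, so replacing $M$ by $\hat M$ in \eqref{goal} costs $O(r^{-1})$.

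Let $f_a(\lambda)$ be $\sqrt{n/|B_a|}\,\Psi_a(\sqrt\lambda)$ times a fixed smooth cutoff. The cutoff is supported in $\mathcal J\cap(0,\infty)$ and equals one near $[\lambda_-,\lambda_+]$. On $\C$ we have $\hat M_a=\tr f_a(S)+\text{const}$. Put
\[
\varphi_a=f_a-\ell_1(f_a)P_1-\ell_2(f_a)P_2 ,
\]
so that $\ell_1(\varphi_a)=\ell_2(\varphi_a)=0$. On $\C$, the vector $\hat M$ is an affine function of $(V,Z)$. Its linear coefficients and the norms $\|\varphi_a\|_{C^{22}}$ are bounded by a fixed power of $r$.

\emph{Step 3: comparison.} Set $H(V,Z)=\chi(V)h_\vartheta(\hat M)$, using this affine function. The derivatives of $h_\vartheta$ of order $j\le3$ are $O(\vartheta^{-j})$, uniformly in $h$. Apply Lemma \ref{Llow} to the data with the function $H$, and to the Gaussian sample with the function $HL_{\tau_n}$. Since $L_{\tau_n}Q_2=Q_{\tau_n}$, the two integrals $\int h_\vartheta(\hat M)\,d\nu^j$ both equal
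\[
EH(V^*,Z^G)+O_\prec(r^{C_1}n^{-\delta/4}),
\]
uniformly in $h$, for an absolute constant $C_1$. Choose $\delta_0=\min\{1/100,\ \delta/(8C_1)\}$. This proves \eqref{goal}.

\emph{Step 4: conclusion.} We have shown that, for every such $\chi$,
\begin{equation}\label{L1}
\int\chi(V)\Big|\frac{d\nu_n}{d\mu_{n,\Sigma}}-L_\tau(V)\Big|\,d\mu_{n,\Sigma}\to0 .
\end{equation}
As $V$ is tight, \eqref{main} holds in $\mu_{n,\Sigma}$-probability. The limit in distribution of $L_\tau(V)$ is positive and has mean one. Le Cam's first lemma gives mutual contiguity, which completes part 1).

For two models with the same $\Sigma$ and $\tau$, \eqref{L1} gives
\[
\limsup_n\TV(\nu_n,\nu_n')\le\int(1-\chi)\,dQ_\tau .
\]
Letting $\chi\uparrow1$ shows that the distance tends to zero. If $\tau\ne2$, the limit laws of $V$ under $\nu_n$ and $\mu_{n,\Sigma}$ differ, so $\TV(\nu_n,\mu_{n,\Sigma})$ does not tend to zero.
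\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take the constant $\delta_0$ that corresponds to $\delta=1/2$, and put $t=n^{-\delta_0}/s_0$. Fix an integer $l$ with $(l-\frac12)\delta_0>2$. Let $\mathcal D$ be one half of the Laplacian on $\R^b$, and set
\[
f_s=\sum_{j<l}\frac{(-s)^j}{j!}\,\mathcal D^jf .
\]
The derivative of $e^{s\mathcal D}f_s$ in $s$ is $(-s)^{l-1}e^{s\mathcal D}\mathcal D^lf/(l-1)!$. Hence $\|e^{t\mathcal D}f_t-f\|_{L^1}=O(t^l)$. Integration by parts shows that the signed density $f_t$ has mass one, mean zero and covariance $(1-t)I$.

By \eqref{smooth}, $|f_t-f|\le tRf$ for a function $R$ with all moments finite under $f$. The negative part of $f_t$ therefore satisfies
\[
\int(1+|v|^2)(f_t)_-\,dv\le\int(1+|v|^2)(tR)^lf\,dv=O(t^l).
\]
Normalize the positive part of $f_t$. The resulting law has moments bounded uniformly in $n$, mean $O(t^l)$ and covariance $(1-t)I+O(t^l)$. An affine map within $O(t^l)$ of the identity makes the mean and covariance exactly $0$ and $(1-t)I$. After convolution with $N(0,tI)$, this correction costs $O(t^{l-1/2})$ in total variation.

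We obtain a centred isotropic block $u'$ with a Gaussian component of variance $t$, with bounded moments, and within $O(t^{l-1/2})$ of $u$ in total variation. Replacing every block by a copy of $u'$ changes the law of $X$ by $O(n^2t^{l-1/2})=o(1)$. The new model satisfies Assumption \ref{A2} by Lemma \ref{Lm}, with the same limit $\tau$. It satisfies Assumption \ref{A3} because $t\Sigma\succeq n^{-\delta_0}I$. So \eqref{L1} and the limit law of $V$ hold for the new model, and hence for the original one. The conclusions follow as in Step 4 above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $u=\sqrt{1-t}\,y+\sqrt t\,g$, where $y$ is symmetric on $\{0,\pm s\}$ with variance one and $s\ge1$. This law satisfies \eqref{smooth}, and $Eu^4=3+(1-t)^2(s^2-3)$ takes every value in $(1,\infty)$. So some i.i.d.\ null has parameter $\tau_1$, and its spectrum merges with that of the alternative in total variation. This proves 1).

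For 2), by \eqref{main} the likelihood ratio of the two spectra is $L_{\tau_1}(V)/L_{\tau_0}(V)+o_P(1)$. The claim follows from contiguity and the Neyman--Pearson lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Sigma=I+hvv^T$. Since $\Sigma\succeq I$, model \eqref{fac} is covered by Theorem \ref{T1} or \ref{T2} whenever $w$ is. In this proof $c$ denotes the limit of $c_n$.

Onatski et al.\ (2013) prove the following. Under $\mu_{n,I}$, the variable $\Lambda_n=\log(d\mu_{n,\Sigma}/d\mu_{n,I})$ equals, up to a deterministic term and $o_P(1)$, a linear spectral statistic with a test function analytic near the M-P support. Its limit law is $N(-d_0^2/2,d_0^2)$, where $d_0^2=-\frac12\log(1-h^2/c)$. In particular $\mu_{n,\Sigma}$ and $\mu_{n,I}$ are mutually contiguous. By part 1) of Theorem \ref{T1}, so are the two laws in the statement.

Let $V$ be centred as for $\Sigma=I$. By Bai and Silverstein (2004), $(V,\Lambda_n)$ is jointly asymptotically normal under $\mu_{n,I}$. The formula $E\tr(S^G)^2=\{(n+1)\tr\Sigma^2+(\tr\Sigma)^2\}/n$ shows that the limiting mean of $V$ under $\mu_{n,\Sigma}$ is
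\[
a=\big(h/\sqrt{2c},\ h^2/(2c)\big).
\]
By Le Cam's third lemma, $a$ is also the limiting covariance of $V$ with $\Lambda_n$. So $\Lambda_n=a^TV-|a|^2/2+R_n$, where under $\mu_{n,I}$ the remainder $R_n$ is asymptotically independent of $V$, with limit law $N(-s^2/2,s^2)$ and $s^2=d_0^2-|a|^2$.

Let $q_\tau$ be the Lebesgue density of $Q_\tau$. By \eqref{main}, the likelihood ratio of the two non-Gaussian spectra is
\[
\frac{L_\tau(V-a)}{L_\tau(V)}\,e^{\Lambda_n}+o_P(1)=\frac{q_\tau(V-a)}{q_\tau(V)}\,e^{R_n}+o_P(1).
\]
Under the non-Gaussian null, \eqref{main} also shows that $(V,R_n)$ converges to $Q_\tau\otimes N(-s^2/2,s^2)$. The log likelihood ratio therefore converges to $N(-d^2/2,d^2)$, with
\[
d^2=\frac{2a_1^2}\tau+a_2^2+s^2=d_0^2+\Big(\frac1\tau-\frac12\Big)\frac{h^2}c .
\]
The Neyman--Pearson lemma gives the stated power.
\end{proof}

\section*{References}
\small
\begin{description}\itemsep0pt
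\item Bai, Z. D. and Silverstein, J. W. (2004). CLT for linear spectral statistics of large-dimensional sample covariance matrices. \emph{Ann. Probab.} 32.
\item Bai, Z. D. and Zhou, W. (2008). Large sample covariance matrices without independence structures in columns. \emph{Statist. Sinica} 18.
\item Baik, J., Ben Arous, G. and P\'ech\'e, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33.
\item Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.
\item Bloemendal, A., Erd\H os, L., Knowles, A., Yau, H.-T. and Yin, J. (2014). Isotropic local laws for sample covariance and generalized Wigner matrices. \emph{Electron. J. Probab.} 19.
\item Bobkov, S. G. and Ledoux, M. (2000). From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10.
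\item Bourgade, P., Erd\H os, L. and Yau, H.-T. (2014). Universality of general $\beta$-ensembles. \emph{Duke Math. J.} 163.
\item Chatterjee, S. (2006). A generalization of the Lindeberg principle. \emph{Ann. Probab.} 34.
\item Chen, G. and Lyu, X. (2026). Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
\item Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23.
\item Erd\H os, L., P\'ech\'e, S., Ram\'irez, J. A., Schlein, B. and Yau, H.-T. (2010). Bulk universality for Wigner matrices. \emph{Comm. Pure Appl. Math.} 63.
\item Erd\H os, L., Schlein, B., Yau, H.-T. and Yin, J. (2012). The local relaxation flow approach to universality of the local statistics for random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48.
\item Fan, Z., Ma, R., Paquette, E. and Wang, Z. (2026). Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.
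\item Finner, H. (1992). A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20.
\item Gu\'edon, O., Lytova, A., Pajor, A. and Pastur, L. (2013). The central limit theorem for linear eigenvalue statistics of the sum of independent matrices of rank one. arXiv:1310.2506.
\item Johnstone, I. M. (2001). On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} 29.
\item Jung, J. H., Chung, H. W. and Lee, J. O. (2021). Detection of signal in the spiked rectangular models. \emph{Proc. ICML}.
\item Lambert, G., Ledoux, M. and Webb, C. (2019). Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47.
\item Ma, R. and Misiakiewicz, T. (2026). The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.
\item Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. \emph{Ann. Statist.} 41.
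\item Pan, G., Gao, J., Yang, Y. and Guo, M. (2012). Independence test for high dimensional random vectors. arXiv:1205.6607.
\item Pan, G. and Zhou, W. (2008). Central limit theorem for signal-to-interference ratio of reduced rank linear receiver. \emph{Ann. Appl. Probab.} 18.
\item Perry, A., Wein, A. S., Bandeira, A. S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: spiked random matrix models. \emph{Ann. Statist.} 46.
\item Pillai, N. S. and Yin, J. (2014). Universality of covariance matrices. \emph{Ann. Appl. Probab.} 24.
\item Tao, T. and Vu, V. (2012). Random covariance matrices: universality of local statistics of eigenvalues. \emph{Ann. Probab.} 40.
\item Yaskov, P. (2015). The necessary and sufficient conditions in the Marchenko--Pastur theorem. arXiv:1511.02711.
\item Yin, Y. and Zhou, W. (2026). Traces of complex dependence: the GHOST framework for high-dimensional covariance inference. arXiv:2605.11372.
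\end{description}

\end{document}
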